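# Global weak solutions of the three-dimensional Ericksen–Leslie equations and the uniaxial limit of the Beris–Edwards system

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that, in three dimensions and for every value of the tumbling parameter, finite-energy weak solutions of the Beris–Edwards $Q$-tensor system subconverge in the uniaxial limit, globally in time, to weak solutions of the Ericksen–Leslie equations. We also construct global Leray–Hopf solutions of the one-constant Ericksen–Leslie equations, with the full Leslie stress, for arbitrary finite-energy data. There is no smallness, symmetry or hemisphere condition, and no defect measure appears. The elastic force is taken in the form $-(\nabla d)^T(\Delta d+|\nabla d|^2d)$. The main point is that this product of two weakly convergent factors passes to the limit even when the elastic energy concentrates.

## 1. Introduction

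Throughout, $\Omega$ is $\mathbb T^3$ or an open subset of $\mathbb R^3$. The spaces $L^2_\sigma$ and $H^1_{0,\sigma}$ are the closures in $L^2$ and $H^1$ of the divergence-free fields in $C_c^\infty(\Omega)$. We write $(\nabla u)_{ij}=\partial_ju_i$, with symmetric part $D$ and skew part $\omega$, and
$$(\operatorname{div}\sigma)_i=\partial_j\sigma_{ij},\qquad ((\nabla w)^Th)_i=\partial_iw\cdot h,\qquad (\nabla w\odot\nabla w)_{ij}=\partial_iw\cdot\partial_jw .$$
All velocities are divergence free, and momentum equations are tested against divergence-free fields.

### 1.1 The two models

The Beris–Edwards system, studied by Paicu and Zarnescu [PZ], describes a nematic liquid crystal by a symmetric trace-free matrix $Q$:
$$
\begin{aligned}
&\partial_tQ+u\cdot\nabla Q=S(Q)\nabla u+\Gamma H,\qquad H=\Delta Q-\varepsilon^{-2}f_B'(Q),\\
&\partial_tu+u\cdot\nabla u+\nabla p=\nu\Delta u-\operatorname{div}\big(S(Q)^*H+\nabla Q\odot\nabla Q\big).
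\end{aligned}\tag{BE}
$$
Here $\nu,\Gamma>0$, $f_B=\frac a2\operatorname{tr}Q^2-\frac b3\operatorname{tr}Q^3+\frac c4(\operatorname{tr}Q^2)^2$, and
$$S(Q)\nabla u=(\xi D+\omega)(Q+\tfrac13I)+(Q+\tfrac13I)(\xi D-\omega)-2\xi(Q+\tfrac13I)\operatorname{tr}(Q\nabla u).$$
Up to a multiple of $I$, the adjoint term $-S(Q)^*H$ is the $H$-dependent stress of [PZ]. The elastic constant is normalised to $1$. The parameter $\varepsilon$ arises by viewing the system of [PZ] at length scale $1/\varepsilon$.

The Ericksen–Leslie theory uses a unit vector $d$. With one elastic constant $k>0$ it reads (see [St, Ch. 4])
$$
\begin{aligned}
&\gamma_1\mathring d+\gamma_2(Dd)_\parallel=k\tau,\qquad \tau=\Delta d+|\nabla d|^2d,\qquad |d|=1,\\
&\partial_tu+u\cdot\nabla u+\nabla p=\operatorname{div}\sigma^L-k(\nabla d)^T\tau .
\end{aligned}\tag{EL}
$$
Here $\mathring d=\partial_td+u\cdot\nabla d-\omega d$, $(Dd)_\parallel=Dd-(d\cdot Dd)d$, and
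$$\sigma^L=\alpha_1(d\cdot Dd)\,d\otimes d+\alpha_2\,\mathring d\otimes d+\alpha_3\,d\otimes\mathring d+\alpha_4D+\alpha_5\,Dd\otimes d+\alpha_6\,d\otimes Dd .$$
We make the usual assumptions: $\gamma_1=\alpha_3-\alpha_2>0$, $\gamma_2=\alpha_6-\alpha_5=\alpha_2+\alpha_3$, and the form
$$\mathcal Q_d(D)=\alpha_4|D|^2+(\alpha_1+\alpha_5+\alpha_6)(d\cdot Dd)^2+\big(\alpha_5+\alpha_6-\gamma_2^2/\gamma_1\big)|(Dd)_\parallel|^2$$
is positive definite on symmetric trace-free matrices. Lin's simplified system [Li] is
$$\partial_td+u\cdot\nabla d=\tau,\qquad \partial_tu+u\cdot\nabla u+\nabla p=\Delta u-(\nabla d)^T\tau .\tag{SEL}$$

### 1.2 Previous results

Paicu and Zarnescu construct global weak solutions of (BE) for $\xi=0$, and motivate the model by its formal reduction to (EL). Two questions arise. Does the reduction hold for weak solutions? Does (EL) have global weak solutions at all? Lin and Liu [LL] raised the corresponding convergence problem for the Ginzburg–Landau approximation of (SEL). Lin and Wang [LW] call three-dimensional existence an outstanding open problem.

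The best results known to me are the following.

* **Two dimensions.** Global weak solutions exist [LLW, Ho]. The Ginzburg–Landau limit holds globally in time [Ko, DHW]. So does the Beris–Edwards limit, for small $\xi$ [XZ].
* **Three dimensions, before singularities.** The limit from (BE) to (EL) is due to Wang, Zhang and Zhang [WZZ]. See [FHM] for the Ginzburg–Landau limit. Singularities do form [HLLW].
* **Three dimensions, large data, all times.** Lin and Wang [LW] solve (SEL) when $d_0$ takes values in a hemisphere, which excludes energy concentration. The recent paper [BN] still uses this condition. Kortum and Wang [KW] treat axisymmetric data without swirl. For general data, only generalised solutions such as the measure-valued solutions of [La] were available.

### 1.3 New results

**Theorem A.** *Let $u_0\in L^2_\sigma$, and let $d_0:\Omega\to\mathbb S^2$ have $\nabla d_0\in L^2$. Then (EL) has a distributional solution on $\Omega\times(0,\infty)$ with these initial data, such that $|d|=1$,*
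$$u\in L^\infty_tL^2_\sigma\cap L^2_{t,\rm loc}H^1_{0,\sigma},\qquad d-d_0\in L^\infty_{t,\rm loc}H^1_0,\qquad \tau,\ \mathring d\in L^2_{t,x},$$
*and, for a.e. $t$,*
$$\tfrac12\int(|u|^2+k|\nabla d|^2)(t)+\int_0^t\!\!\int\Big(\mathcal Q_d(D)+\frac{k^2}{\gamma_1}|\tau|^2\Big)\le\tfrac12\int(|u_0|^2+k|\nabla d_0|^2).$$
*For a.e. $t$, the map $d(t)$ is in $H^2_{\rm loc}$ outside a relatively closed set of finite length. On $\mathbb T^3$, the solution coincides with the smooth solution with the same data as long as one exists. The same statements hold for (SEL), with $k=1$ and dissipation $|\nabla u|^2+|\tau|^2$.*

**Theorem B.** *Let $\xi\in\mathbb R$, $b,c>0$ and $a<b^2/(27c)$, and put $s=(b+\sqrt{b^2-24ac})/(4c)$. Let $(u_\varepsilon,Q_\varepsilon)$, $\varepsilon\to0$, be any weak solutions of (BE) that satisfy the energy inequality and have well-prepared finite-energy data (see §2). Then a subsequence converges, globally in time, to a pair $(u,Q)$ with $Q=s(d\otimes d-\frac13I)$. This pair is a weak solution of (EL), written for the line field $\pm d$, with the coefficients (2.4), and it satisfies the energy inequality.*

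The same proof gives the global convergence of the Lin–Liu approximation to (SEL). All these results follow from a local weak continuity theorem for the elastic force, Theorem C in §2.

### 1.4 The form of the elastic force

In (EL) the force is the integrable function $(\nabla d)^T\tau$, as in [St]. Lin and Wang, like much of the mathematical literature, use the *stress form* $\operatorname{div}(\nabla d\odot\nabla d)$. Wherever $d\in H^2_{\rm loc}$,
$$(\nabla d)^T\tau=\operatorname{div}\big(\nabla d\odot\nabla d-\tfrac12|\nabla d|^2I\big),\tag{1.1}$$
so the two forms differ only by a pressure.

Our solutions satisfy (EL) on all of $\Omega$, across their singularities. I prove (1.1) only off the closed set in Theorem A. Thus the existence problem is solved here in the force form, and I do not claim the stress form across the singular set.

There is a reason to use the force form: the stress form is not preserved under weak limits of solutions. This is the phenomenon found by Ding, Li and Li [DLL], and an example is short.

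Consider $z^2+\lambda/z$ on the Riemann sphere, with $0$ the south pole. Its energy density has threefold symmetry about the vertical axis. As $\lambda\to0$, this density tends to that of $z^2$, of mass $8\pi$, plus an atom of mass $4\pi$ at $0$. By the intermediate value theorem, precomposing with suitable dilations from a compact set puts the centre of mass at the origin. The $0$-homogeneous extensions to the unit ball, with $u=0$, are then steady solutions in both forms. A weak limit still solves (EL), but for it the right side of (1.1) equals $-4\pi e_3\delta_0$, which is not a gradient.

### 1.5 The idea

At most times, energy concentrates only near a one-dimensional set. Such a set has zero $H^1$-capacity in $\mathbb R^3$, so a fluid with finite dissipation should be unable to carry a force on it. This is the mechanism behind Stokes' paradox.

To use it, we modify a test field so that it vanishes on the concentration set. The modified field must remain bounded and divergence free, and it must be regular in time, although we have no bound on the speed of that set. We obtain the first two properties by pulling the field back under maps that have rank at most one near the set. For the third, we treat the scales one after another: the transport equation shows that a feature of size $r$ persists for a time of about $r^{3/2}$, much longer than the viscous time $r^2$.

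Modifying test functions to avoid concentrations goes back to DiPerna and Majda [DM]. The rank-one maps are in the spirit of Federer and Fleming [FF]. Monotonicity on time slices is taken from [LW], and the truncation argument in §5 from Boccardo and Murat [BM].

## 2. A common framework

Let $W:\mathbb R^m\to[0,\infty)$ be smooth and satisfy the following conditions.

* **(W1)** $N=W^{-1}(0)$ is a compact smooth submanifold, and $W''$ is positive definite on its normal spaces.
* **(W2)** For some $R\ge1$ and all $|y|\ge R$: $W(y)\ge C^{-1}|y|^4$, $|W'(y)|\le C|y|^3$ and $y\cdot W'(y)\ge0$.
* **(W3)** $W$ is invariant under a compact subgroup of $O(m)$ that acts transitively on $N$.

Let $\mathbb M$ be the space of trace-free $3\times3$ matrices. Let $S(y):\mathbb M\to\mathbb R^m$ be linear and $V(y):\mathbb M\to\mathbb M$ be symmetric, both smooth in $y$, with
$$|S(y)|\le C(1+|y|^2),\qquad C^{-1}|B+B^T|^2\le V(y)B:B\le C|B|^2.\tag{2.1}$$
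Put $e_\varepsilon(w)=\frac12|\nabla w|^2+\varepsilon^{-2}W(w)$. For $\Gamma>0$, consider
$$
\begin{aligned}
&\partial_tw+u\cdot\nabla w=S(w)\nabla u+\Gamma h,\qquad h=\Delta w-\varepsilon^{-2}W'(w),\\
&\partial_tu+u\cdot\nabla u+\nabla p=\operatorname{div}\big(V(w)\nabla u-S(w)^*h\big)-(\nabla w)^Th .
\end{aligned}\tag{$P_\varepsilon$}
$$

For $y\in N$, split $S=S_\parallel+S_\perp$ into its parts tangent and normal to $N$, and set $\tilde V=V+\Gamma^{-1}S_\perp^*S_\perp$. The tension of a map $w\in H^1_{\rm loc}(\Omega;N)$ is the distribution $\tau=\Delta w-\mathrm{II}_w(\nabla w,\nabla w)$, where $\mathrm{II}$ is the second fundamental form of $N$. The limit system is
$$
\begin{aligned}
&\partial_tw+u\cdot\nabla w=S_\parallel(w)\nabla u+\Gamma\tau,\qquad w\in N,\\
&\partial_tu+u\cdot\nabla u+\nabla p=\operatorname{div}\big(\tilde V(w)\nabla u-S_\parallel(w)^*\tau\big)-(\nabla w)^T\tau .
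\end{aligned}\tag{$P_0$}
$$

Fix $u_0\in L^2_\sigma$ and $w_0:\Omega\to N$ with $\nabla w_0\in L^2$. A *weak solution* of $(P_\varepsilon)$ satisfies, on every finite time interval,
$$u\in L^\infty_tL^2_\sigma\cap L^2_tH^1_{0,\sigma},\qquad w-w_0\in L^\infty_tH^1_0,\qquad h\in L^2_{t,x}.$$
It solves the initial value problem in distributions, and for a.e. $t$ it satisfies
$$\int\big(\tfrac12|u|^2+e_\varepsilon(w)\big)(t)+\int_0^t\!\!\int\big(V(w)\nabla u:\nabla u+\Gamma|h|^2\big)\le\int\big(\tfrac12|u|^2+e_\varepsilon(w)\big)(0).\tag{2.2}$$
Since $W'(w)\in L^2_{\rm loc}$, we have $w(t)\in H^2_{\rm loc}$ for a.e. $t$, and
$$(\nabla w)^Th=\operatorname{div}\big(\nabla w\odot\nabla w-e_\varepsilon(w)I\big).\tag{2.3}$$
So for $\varepsilon>0$ the force and stress forms agree, and this is the usual notion of weak solution.

Weak solutions of $(P_0)$ are defined in the same way, with $\frac12|\nabla w|^2,\tilde V,\tau$ in place of $e_\varepsilon,V,h$. Data $(u_0^\varepsilon,w_0^\varepsilon)$ are *well prepared* if
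$$u_0^\varepsilon\to u_0\text{ in }L^2_\sigma,\qquad w_0^\varepsilon-w_0\to0\text{ in }H^1_0,\qquad \varepsilon^{-2}\int W(w_0^\varepsilon)\to0.$$

**Theorem 2.1.** *Assume (W1)–(W3) and (2.1).*

1. *For each $\varepsilon\in(0,1]$, $(P_\varepsilon)$ has a global weak solution with data $(u_0,w_0)$.*
2. *Every sequence of weak solutions with $\varepsilon\to0$ and well-prepared data has a subsequence converging to a weak solution $(u,w)$ of $(P_0)$ with data $(u_0,w_0)$. The convergence is in $L^2(0,T;L^2_{\rm loc})\times C([0,T];L^2_{\rm loc})$ for every $T$.*
3. *For a.e. $t$, this limit satisfies $w(t)\in H^2_{\rm loc}(\Omega\setminus\Sigma_t)$, where $\Sigma_t$ is relatively closed and $\mathcal H^1(\Sigma_t)$ is bounded by a constant times the initial energy.*
4. *If $\Omega=\mathbb T^3$ and $(P_0)$ has a smooth solution on $[0,T]$, then every weak solution with the same data coincides with it on $[0,T]$.*

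The core of the proof is the following local statement. It requires no initial or boundary condition and no local energy inequality.

**Theorem C.** *Assume (W1) and (W2). Let $\Omega$ be bounded or $\mathbb T^3$, and let $T<\infty$. For a sequence $\varepsilon\to0$, suppose that on $\Omega\times(0,T)$*
$$
\begin{gathered}
h_\varepsilon=\Delta w_\varepsilon-\varepsilon^{-2}W'(w_\varepsilon),\qquad \partial_tw_\varepsilon+u_\varepsilon\cdot\nabla w_\varepsilon=g_\varepsilon,\qquad\operatorname{div}u_\varepsilon=0,\\
\partial_tu_\varepsilon+u_\varepsilon\cdot\nabla u_\varepsilon+\nabla p_\varepsilon=\operatorname{div}\sigma_\varepsilon-(\nabla w_\varepsilon)^Th_\varepsilon,\\
\operatorname*{ess\,sup}_t\int e_\varepsilon(w_\varepsilon)+\int_0^T\big(\|u_\varepsilon\|_{H^1}^2+\|h_\varepsilon\|_2^2+\|g_\varepsilon\|_2+\|\sigma_\varepsilon\|_2\big)\,dt\le M .
\end{gathered}
$$
*If $w_\varepsilon\to w$ and $h_\varepsilon\rightharpoonup h$ in $L^2(\Omega\times(0,T))$, then*
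$$\iint h_\varepsilon\cdot(\varphi\cdot\nabla w_\varepsilon)\longrightarrow\iint h\cdot(\varphi\cdot\nabla w)$$
*for every divergence-free $\varphi\in C_c^\infty(\Omega\times(0,T))$.*

### Deduction of Theorem A from Theorem 2.1

Rescaling $t$ and $u$, we may assume $k=1$. Take $W=\frac14(1-|y|^2)^2$ on $\mathbb R^3$. For (SEL), take $S=0$, $V=\mathrm{Id}$ and $\Gamma=1$. Then $(P_\varepsilon)$ is the Lin–Liu system and $(P_0)$ is (SEL).

For (EL), take $\Gamma=1/\gamma_1$ and, for $d\in\mathbb S^2$,
$$S(d)\nabla u=\omega d-\frac{\gamma_2}{\gamma_1}(Dd)_\parallel,\qquad V(d)\nabla u:\nabla u=\mathcal Q_d(D).$$
Extend $S$ and $V$ to $\mathbb R^3$ by a cutoff, with $S=0$ and $V=\mathrm{Id}$ far from the sphere. Then $S_\perp=0$. If $B\in\mathbb M$ has symmetric and skew parts $D'$ and $\omega'$, then
$$
\begin{aligned}
\sigma^L:B={}&\gamma_2\,\mathring d\cdot D'd-(\gamma_1\mathring d+\gamma_2Dd)\cdot\omega'd+\alpha_4D:D'\\
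&+\alpha_1(d\cdot Dd)(d\cdot D'd)+(\alpha_5+\alpha_6)Dd\cdot D'd .
\end{aligned}
$$
Substituting $\gamma_1\mathring d=\tau-\gamma_2(Dd)_\parallel$ gives $\sigma^L:B=V(d)\nabla u:B-\tau\cdot S(d)B$. Hence $(P_0)$ is (EL).

### Deduction of Theorem B from Theorem 2.1

Take $W=f_B-\min f_B$ and $V\nabla u=2\nu D$. By (2.3), $(P_\varepsilon)$ is (BE). The minimum set is the $SO(3)$-orbit $N=\{s(d\otimes d-\frac13I):|d|=1\}$; see [MZ]. The normal eigenvalues of $W''$ are $\frac s3(4cs-b)$, $bs$ and $bs$, all positive. So (W1)–(W3) hold.

The double cover $\mathbb S^2\to N$ multiplies the metric by $2s^2$. Let $D_0$ be the trace-free part of the quadratic form $D$ restricted to $d^\perp$. On $N$, direct substitution gives
$$S_\parallel\nabla u=s(v\otimes d+d\otimes v),\qquad v=\omega d+\frac{\xi(2+s)}{3s}(Dd)_\parallel,$$
$$S_\perp\nabla u=\xi(1-s)\Big[(1+2s)(d\cdot Dd)\big(d\otimes d-\tfrac13I\big)+\tfrac23D_0\Big].$$
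Also $|D|^2=\frac32(d\cdot Dd)^2+2|(Dd)_\parallel|^2+|D_0|^2$. Comparing with the previous computation, $(P_0)$ is (EL) for the line field $\pm d$, with coefficients determined by
$$
\begin{gathered}
k=2s^2,\qquad\gamma_1=\frac{2s^2}\Gamma,\qquad\gamma_2=-\frac{2\xi s(2+s)}{3\Gamma},\qquad \alpha_4=2\nu+\frac{4\xi^2(1-s)^2}{9\Gamma},\\
\alpha_5+\alpha_6=\frac{2\xi^2s(4-s)}{3\Gamma},\qquad\alpha_1=-\frac{2\xi^2s^2(3-2s)(1+2s)}{3\Gamma}.
\end{gathered}\tag{2.4}
$$
These agree with the coefficients found for smooth solutions in [WZZ].

## 3. Estimates at a fixed time

In this section $w\in H^1_{\rm loc}$ and $h=\Delta w-\varepsilon^{-2}W'(w)\in L^2$. Thus $w\in H^2_{\rm loc}\subset C^{1/2}_{\rm loc}$. Set
$$\Theta(x,r)=\frac1r\int_{B_r(x)}e_\varepsilon(w).$$
Let $\pi$ be the nearest point projection onto $N$, and let $n(y)=y-\pi(y)$. By (W1) there is $\delta_0>0$ such that $\pi$ is smooth on the $2\delta_0$-neighbourhood of $N$ and, for $\operatorname{dist}(y,N)\le\delta_0$,
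$$W'\cdot n\ge C^{-1}|n|^2,\qquad|W'|\le C|n|,\qquad W''\ge-C|W'|\,\mathrm{Id}.\tag{3.1}$$

**Lemma 3.1** (cf. [LW, Lemma 3.1]). *For $r\le\rho$,*
$$\Theta(x,r)^{1/2}\le\Theta(x,\rho)^{1/2}+(2\rho)^{1/2}\|h\|_{L^2(B_\rho(x))}.$$

*Proof.* Take the centre to be $0$. Multiply (2.3) by $x$ and integrate over $B_r$. For a.e. $r$ this gives
$$r^2\Theta'(r)=r\int_{\partial B_r}|\partial_rw|^2+2\varepsilon^{-2}\int_{B_r}W(w)-\int_{B_r}h\cdot(x\cdot\nabla w).$$
Hence $\Theta'\ge-(2\Theta/r)^{1/2}\|h\|_{L^2(B_\rho)}$. Integrate this inequality. ∎

**Lemma 3.2.** *There are $\eta\in(0,1)$ and $C$, depending only on $W$, with the following property for all $\varepsilon>0$. If $\Theta(x,\rho)+\rho\|h\|^2_{L^2(B_\rho(x))}\le\eta$, then*
$$\rho\int_{B_{\rho/4}(x)}|\nabla^2w|^2\le C,\qquad [w]_{C^{1/2}(B_{\rho/4}(x))}\le C\rho^{-1/2}.$$

*Proof.* By scaling, let the ball be $B_1$. The second bound follows from the first by Sobolev embedding.

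*Step 1: $\varepsilon\ge1/8$.* Here we only need $\int_{B_1}(e_\varepsilon+|h|^2)\le1$. By (W2), $\|w\|_4^4\le C\varepsilon^2$, so $\|w\|_6\le C\varepsilon^{1/2}$. Therefore $\|\Delta w\|_2\le1+C\varepsilon^{-2}\varepsilon^{3/2}\le C$, and $\|\nabla w\|_{H^1(B_{1/2})}\le C$.

*Step 2: closeness to $N$.* Now let $\varepsilon<1/8$. Lemma 3.1 gives
$$\Theta(y,r)\le C\eta\qquad(y\in B_{3/4},\ r\le1/4).\tag{3.2}$$
Apply Step 1 to $\tilde w=w(y+\varepsilon\,\cdot)$. It has bounded $C^{1/2}$ seminorm on $B_{1/2}$, and $\int_{B_1}W(\tilde w)\le C\eta$. For small $\eta$ this forces $\operatorname{dist}(w(y),N)\le\delta_0$ for all $y\in B_{3/4}$.

*Step 3: a second-order estimate.* Put $f=\varepsilon^{-2}W'(w)$. By (3.1), $\nabla w:\nabla f\ge-C|f||\nabla w|^2$ on $B_{3/4}$. For a cutoff $\zeta$ supported in $B_{1/2}$,
$$\int\zeta^2|h|^2=\int\zeta^2\big(|\Delta w|^2+|f|^2+2\nabla w:\nabla f\big)+4\int\zeta\,(\nabla\zeta\cdot\nabla w)\cdot f .$$
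Young's inequality and the interior estimate for the Laplacian give
$$\int\zeta^2|\nabla^2w|^2\le C\int\big(\zeta^2|h|^2+|\nabla\zeta|^2|\nabla w|^2+\zeta^2|\nabla w|^4\big).\tag{3.3}$$

*Step 4: absorption.* Suppose $v\in H^1(\mathbb R^3)$ and $\int_{B_r(y)}|v|^2\le\mu r$ for all balls. With $\mathcal M$ the maximal function,
$$|v|\le Cr\,\mathcal M|\nabla v|+C\mu^{1/2}/r\qquad\text{a.e., for all }r>0.$$
Optimising in $r$, as in [He], gives $\int|v|^4\le C\mu\int|\nabla v|^2$.

By (3.2), this applies with $\mu=C\eta$ to $v=\tilde\zeta\nabla w$, for any cutoff $0\le\tilde\zeta\le1$ supported in $B_{1/2}$. Choose $\tilde\zeta=1$ on the support of $\zeta$. Then (3.3) shows that $\Phi(r)=\int_{B_r}|\nabla^2w|^2$ satisfies
$$\Phi(r)\le C\eta\,\Phi(r')+C(r'-r)^{-2}\qquad(\tfrac14\le r<r'\le\tfrac12).$$
Take $C\eta\le1/8$ and iterate along $r_i=\frac12-2^{-i-2}$. Since $\Phi(\frac12)<\infty$, we obtain $\Phi(\frac14)\le C$. ∎

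**Lemma 3.3.** *Let $\Omega$ be bounded or $\mathbb T^3$, let $\varepsilon\le1$, and suppose $\int_\Omega e_\varepsilon(w)\le M$. For $U'\Subset\Omega$,*
$$\|w\|^2_{L^\infty(U')}+\|\Delta w\|_{L^1(U')}\le C(1+\|h\|_2),$$
*where $C$ depends only on $W,M,U',\Omega$.*

*Proof.* The energy bounds $w$ in $L^6_{\rm loc}$. By (W2) and Kato's inequality, $\Delta(|w|-R)_+\ge-|h|$. For $x\in U'$ and $\rho$ at most a fixed $\rho_0$, the mean value inequality gives
$$(|w(x)|-R)_+\le C\rho^{-1/2}+C\rho^{1/2}\|h\|_2 .$$
Taking $\rho=\rho_0/(1+\|h\|_2)$ proves the first bound.

For the second, extend $n$ from the $\delta_0$-neighbourhood of $N$ to a smooth compactly supported map. Put $f_\kappa=(|n|^2+\kappa^2)^{1/2}$. Uniformly in $\kappa>0$, we have $|f_\kappa'|\le C$ and $f_\kappa''\ge-C\,\mathrm{Id}$. For a cutoff $\zeta\ge0$, integration by parts gives
$$\int\zeta\,\varepsilon^{-2}W'(w)\cdot f_\kappa'(w)=\int\zeta\,(\Delta w-h)\cdot f_\kappa'(w)\le C(1+\|h\|_2).$$
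Where $\operatorname{dist}(w,N)>\delta_0$, we have $\varepsilon^{-2}|W'(w)|\le Ce_\varepsilon(w)$. Elsewhere, (3.1) gives $W'\cdot f_\kappa'\ge C^{-1}|n|^2/f_\kappa$. Letting $\kappa\to0$ and using $|W'|\le C|n|$, we bound $\int\zeta\varepsilon^{-2}|W'(w)|$ by $C(1+\|h\|_2)$. ∎

## 4. Collapsing a one-dimensional set

**Lemma 4.1.** *Let $\Lambda\ge1$, $\delta=10^{-7}/\Lambda$ and $\rho>0$. Let $Z\subset\mathbb R^3$ be compact. Suppose that for each $x\in Z$, the set $Z\cap B_{3\rho}(x)$ is covered by at most $\Lambda/\delta$ balls of radius $\delta\rho$. Then there is a smooth map $Y:\mathbb R^3\to\mathbb R^3$ such that:*

* *$|Y(x)-x|\le3\rho$ and $|\nabla Y|+\rho|\nabla^2Y|\le C(\Lambda)$;*
* *$Y-\mathrm{id}$ is supported in $\{\operatorname{dist}(\cdot,Z)<3\delta\rho\}$;*
* *$\operatorname{rank}\nabla Y\le1$ on $Z'=\{\operatorname{dist}(\cdot,Z)<\delta\rho\}$.*

*Proof.* By scaling, let $\rho=1$. Choose a maximal $\frac12$-separated set $x_1,\dots,x_n$ in $Z$. We choose radii $R_i\in[1,2]$ one after another, so that the shells $S_i=\{R_i\le|x-x_i|\le R_i+\delta\}$ satisfy:

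(a) $S_i\cap Z'$ is covered by at most $10\Lambda$ balls of radius $2\delta$;

(b) $S_i\cap S_j\cap Z'=\emptyset$ for $j<i$.

A ball of radius $2\delta$ meets $S_i$ only when $R_i$ lies in an interval of length $5\delta$. The set $Z'\cap\overline B_{2+\delta}(x_i)$ is covered by at most $\Lambda/\delta$ such balls. On average over $R_i\in[1,2]$, the shell therefore meets at most $5\Lambda$ of them. So (a) holds for a set of radii of measure at least $\frac12$.

Only the indices $j$ with $|x_j-x_i|<5$ matter for (b), and there are fewer than $10^4$ of them. By (a) for these indices, (b) excludes a set of radii of measure at most $10^4\cdot10\Lambda\cdot5\delta<\frac12$. Hence a suitable $R_i$ exists.

Let $\beta_i$ be a standard cutoff, equal to $1$ on $B_{R_i}(x_i)$ and to $0$ outside $B_{R_i+\delta}(x_i)$. Put $\zeta_i=\beta_i\prod_{j<i}(1-\beta_j)$. Then $\sum\zeta_i=1$ on the $3\delta$-neighbourhood of $Z$. Let $\chi$ be a standard cutoff supported in that neighbourhood and equal to $1$ on $Z'$. Define
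$$Y(x)=x+\chi(x)\sum_i\zeta_i(x)(x_i-x).$$
The first two properties follow because the supports of the $\beta_i$ have bounded overlap. On $Z'$, the map $Y=\sum\zeta_ix_i$ is a function of $(\beta_1,\dots,\beta_n)$. By (b), at most one $\nabla\beta_i$ is nonzero at each point of $Z'$. This proves the rank bound. ∎

The same construction works on $\mathbb T^3$ for small $\rho$, with $x_i-x$ read in a local chart.

For a vector field $\psi$, define
$$Y^*\psi=\operatorname{adj}(\nabla Y)\,(\psi\circ Y),$$
where $\operatorname{adj}$ is the adjugate matrix. Piola's identity gives $\operatorname{div}Y^*\psi=\det(\nabla Y)\,(\operatorname{div}\psi)\circ Y$. Thus **$Y^*$ preserves divergence-free fields, and $Y^*\psi=0$ on $Z'$**, because all $2\times2$ minors of $\nabla Y$ vanish there.

## 5. Proof of Theorem C

Assume $\varepsilon\le1$ and $\|\varphi\|_\infty\le1$. Choose open sets $U\Subset U'\Subset\Omega$ with $\operatorname{supp}\varphi\subset U\times(0,T)$. Choose a small $R_0>0$ such that $B_{2R_0}(x)\subset U'$ for $x\in\overline U$. On the torus, take $U=U'=\mathbb T^3$.

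We use a large parameter $A$ and a small parameter $\ell$, and take limits in the order $\varepsilon\to0$, $\ell\to0$, $A\to\infty$. Constants $C$ are independent of $\varepsilon$, $\ell$, $A$ and the stage $k$ of the iteration below. Constants $C_A$, and the required smallness of $\ell$, may also depend on $A$. In Steps 1–4 we fix $\varepsilon$ and drop it from the notation.

### Step 1. Good times

Put
$$F(t)=1+\|u(t)\|_{H^1}^2+\|h(t)\|_2^2+\|g(t)\|_2 .$$
Use the representative of $w$ in $C([0,T];L^1)$. Discard the null set of times at which the energy bound or the equation defining $h$ fails. Let $G$ be the set of remaining times $t$ such that $F(t)\le A$ and $\int_IF\le A|I|$ for every interval $I\subset(0,T)$ containing $t$. By the maximal inequality,
$$|(0,T)\setminus G|\le C/A.\tag{5.1}$$

Let $w^r$ be the spatial mollification of $w$ with a standard kernel supported in $B_r$, where $r\le R_0$. Since $\partial_tw=g-\operatorname{div}(w\otimes u)$, Lemma 3.3 gives, on $U$,
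$$|\partial_tw^r|\le Cr^{-3/2}\big(\|g\|_2+\|w\|_{L^\infty(U')}\|u\|_{L^6(U')}\big)\le Cr^{-3/2}F(t).$$
Therefore
$$|w^r(x,t)-w^r(x,s)|\le CA\,r^{-3/2}|t-s|\qquad(x\in U,\ s,t\in G).\tag{5.2}$$

### Step 2. Concentration sets

Assume $\ell\le\min\{\eta/(16A),R_0/4\}$. For $s\in G$ and $r\le\ell$, define the compact set
$$Z(s,r)=\{x\in\overline U:\ \Theta(x,r)\ge\eta/2\text{ at time }s\}.$$
By Lemma 3.2,
$$|w(y,s)-w(x,s)|\le C\big(|y-x|/r\big)^{1/2}\qquad\text{if }x\in U\setminus Z(s,r),\ |y-x|<r/4.\tag{5.3}$$
At time $s$, Lemma 3.1 gives the two bounds
$$\int_{B_\rho(x)}e_\varepsilon\ge\frac{\eta\rho}8\quad(x\in Z(s,r),\ r\le\rho\le\ell),\qquad\int_{B_\rho(x)}e_\varepsilon\le C_A\rho\quad(x\in\overline U,\ \rho\le R_0).$$

For $r\le\rho\le\ell$, a $2\rho$-separated subset of $Z(s,r)$ therefore has at most $8M/(\eta\rho)$ points. Hence
$$|\{\operatorname{dist}(\cdot,Z(s,r))<\rho\}|\le C\rho^2.\tag{5.4}$$

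Similarly, let $\delta\in(0,1)$, $2r/\delta\le\rho\le\ell$ and $x\in Z(s,r)$. The balls of radius $\delta\rho/2$ about a $\delta\rho$-separated subset of $Z(s,r)\cap B_{3\rho}(x)$ are disjoint and lie in $B_{4\rho}(x)$. Such a subset has at most $\Lambda/\delta$ points, where $\Lambda=\Lambda(A)\ge1$ does not depend on $\delta$.

From now on, fix $\delta=10^{-7}/\Lambda$. Lemma 4.1 then applies to $Z(s,r)$ at every scale $\rho\in[2r/\delta,\ell]$.

### Step 3. The modified test field

For $k\ge0$, set
$$\ell_k=\ell^{(1.02)^k},\qquad J_k=\big\lfloor\log_4\ell_k^{-0.01}\big\rfloor,\qquad\rho_{kj}=4^{-j}\ell_k\quad(1\le j\le J_k).$$
For small $\ell$,
$$\rho_{kj}\ge\ell_k^{1.01},\qquad\delta\rho_{kj}\ge4\ell_{k+1},\qquad\sum_{n\ge k}\ell_n\le2\ell_k,\qquad J_k\ge C^{-1}(1.02)^k|\log\ell|.\tag{5.5}$$

For each $k$, choose a smooth nonnegative partition of unity $(\theta_{ki})_{i\in\mathbb Z}$ in time. We require that $\theta_{ki}$ is supported in an interval $I_{ki}$ of length $2\ell_k^{8/5}$, that each time lies in at most two of these intervals, and that $|\theta_{ki}'|\le C\ell_k^{-8/5}$.

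If $I_{ki}$ meets $G$, pick $s_{ki}\in I_{ki}\cap G$ and put $Z_{ki}=Z(s_{ki},\ell_{k+1})$. Otherwise put $Z_{ki}=\emptyset$. Let $Y_{kij}$ be the map of Lemma 4.1 for $Z_{ki}$ at scale $\rho_{kj}$; it is the identity if $Z_{ki}$ is empty. Define $\psi_0=\varphi$ and
$$\psi_{k+1}(\cdot,t)=\sum_i\theta_{ki}(t)\,\frac1{J_k}\sum_{j=1}^{J_k}Y_{kij}^*\psi_k(\cdot,t).$$
Each $\psi_k$ is smooth and divergence free. Since $|Y_{kij}-\mathrm{id}|<\ell_k$,
$$\psi_k(\cdot,t)=0\text{ on }B_{\ell_k}(x)\quad\Longrightarrow\quad\psi_{k+1}(x,t)=0.\tag{5.6}$$
In particular, for small $\ell$ all the $\psi_k$ have compact support in $U\times(0,T)$.

We claim that, for small $\ell$ and all $k$,
$$\|\psi_k\|_\infty\le1+C_A\sum_{n<k}J_n^{-1}\le2,\qquad\|\nabla\psi_k\|_\infty\le\ell_k^{-1},\qquad\|\partial_t\psi_k\|_\infty\le\ell_k^{-8/5}.\tag{5.7}$$
This holds for $k=0$. Suppose it holds for $k$. Then
$$|Y_{kij}^*\psi_k|\le C_A,\qquad|\nabla Y_{kij}^*\psi_k|\le C_A\rho_{kj}^{-1},\qquad|\partial_tY_{kij}^*\psi_k|\le C_A\ell_k^{-8/5}.\tag{5.8}$$
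Hence $\|\nabla\psi_{k+1}\|_\infty\le C_A\ell_k^{-1.01}\le\ell_{k+1}^{-1}$ and $\|\partial_t\psi_{k+1}\|_\infty\le C_A\ell_k^{-8/5}\le\ell_{k+1}^{-8/5}$.

For fixed $i$, the layers $\{\delta\rho_{kj}\le\operatorname{dist}(\cdot,Z_{ki})<3\delta\rho_{kj}\}$ are pairwise disjoint. Outside the $j$-th layer, $Y_{kij}^*\psi_k$ equals either $0$ or $\psi_k$. Therefore $\|\psi_{k+1}\|_\infty\le\|\psi_k\|_\infty+C_A/J_k$. Together with (5.5), this proves (5.7).

Next we estimate $z_k=\psi_{k+1}-\psi_k$. By (5.4), the field $Y_{kij}^*\psi_k-\psi_k$ is supported in a time-independent set of measure at most $C\rho_{kj}^2$. Expanding the square and using (5.8),
$$\Big\|\sum_j\nabla(Y_{kij}^*\psi_k-\psi_k)\Big\|_2^2\le C_A\sum_{j\le j'}\frac{\rho_{kj'}^2}{\rho_{kj}\rho_{kj'}}\le C_AJ_k .$$
So $\|\nabla z_k(t)\|_2\le C_AJ_k^{-1/2}$. At each time, $z_k$ and $\partial_tz_k$ are supported in a set of measure at most $C\ell_k^2$. Hence
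$$\|\partial_tz_k(t)\|_{6/5}\le C_A\ell_k^{5/3-8/5}=C_A\ell_k^{1/15}.$$
Summing over $k$, we obtain for all $n$ and $t$
$$
\begin{gathered}
\|\nabla(\psi_n-\varphi)(t)\|_2+\|\partial_t(\psi_n-\varphi)(t)\|_{6/5}\le C_A|\log\ell|^{-1/2},\\
|\{x:\psi_n(x,t)\ne\varphi(x,t)\}|\le C\ell^2 .
\end{gathered}\tag{5.9}
$$

### Step 4. Where the test field is nonzero, $w$ is close to its mollification

Let $t\in G$, suppose $\psi_n(x,t)\ne0$, and let $k<n$. We claim there is an index $i$ with $\theta_{ki}(t)\ne0$ and $x\notin Z_{ki}$.

If not, then by (5.5) every term defining $\psi_{k+1}(\cdot,t)$ vanishes on $B_{4\ell_{k+1}}(x)$. By (5.6), the later stages reduce the radius of this ball by at most $2\ell_{k+1}$ in total. This gives $\psi_n(x,t)=0$, a contradiction.

For this $i$, the interval $I_{ki}$ contains the good time $t$. So $s=s_{ki}$ is defined, $|t-s|\le2\ell_k^{8/5}$, and $x\notin Z(s,\ell_{k+1})$. Apply (5.3) at time $s$, and then (5.2):
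$$|w^{\ell_{k+2}}-w^{\ell_{k+3}}|(x,t)\le C\Big(\frac{\ell_{k+2}}{\ell_{k+1}}\Big)^{1/2}+CA\,\ell_{k+3}^{-3/2}\ell_k^{8/5}\le C_A\ell_k^{1/200}.$$
Here we used $(\ell_{k+2}/\ell_{k+1})^{1/2}=\ell_{k+1}^{0.01}$ and $\frac85-\frac32(1.02)^3>0.008$. Summing over $k<n$ gives
$$|w^{\ell_2}-w^{\ell_{n+2}}|(x,t)\le C_A\ell^{1/200}.$$

For our fixed $\varepsilon$, the maps $w(t)$, $t\in G$, are uniformly bounded in $H^2_{\rm loc}\subset C^{1/2}_{\rm loc}$. We can therefore choose $n=n(\varepsilon,A,\ell)$ such that $|w-w^{\ell_{n+2}}|\le\ell^{1/200}$ on $U\times G$.

Restore the subscript $\varepsilon$, and write $\psi_\varepsilon=\psi_n$, $G_\varepsilon=G$ and $r=\ell_2$. Note that $r$ does not depend on $\varepsilon$. We have proved
$$|w_\varepsilon-w_\varepsilon^r|\le\lambda:=C_A\ell^{1/200}\qquad\text{on }\{\psi_\varepsilon\ne0\}\cap(U\times G_\varepsilon).\tag{5.10}$$

### Step 5. Gradients on the support of the test field

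Fix $t\in G_\varepsilon$, and let $v$ be a component of $w_\varepsilon-w_\varepsilon^r$. Let $T_\lambda v=\max(-\lambda,\min(v,\lambda))$. Take a cutoff $\zeta\ge0$, equal to $1$ on $U$ and supported in the $R_0$-neighbourhood of $U$. By the $L^1$ bound of Lemma 3.3,
$$\int_{\{|v|\le\lambda\}}\zeta|\nabla v|^2=-\int T_\lambda v\,(\zeta\Delta v+\nabla\zeta\cdot\nabla v)\le C_A\lambda .$$
With (5.7) and (5.10), this gives
$$\|\psi_\varepsilon\cdot\nabla(w_\varepsilon-w_\varepsilon^r)\|^2_{L^2(U\times G_\varepsilon)}\le C_A\ell^{1/200}.\tag{5.11}$$

Now write
$$\psi_\varepsilon\cdot\nabla w_\varepsilon-\varphi\cdot\nabla w=\psi_\varepsilon\cdot\nabla(w_\varepsilon-w_\varepsilon^r)+\psi_\varepsilon\cdot\nabla(w_\varepsilon^r-w^r)+\psi_\varepsilon\cdot\nabla(w^r-w)+(\psi_\varepsilon-\varphi)\cdot\nabla w,$$
and estimate the four terms in $L^2(U\times G_\varepsilon)$.

* The first is controlled by (5.11).
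* The second tends to $0$ as $\varepsilon\to0$, because $r$ is fixed.
* The third tends to $0$ as $\ell\to0$, uniformly in $\varepsilon$, because $\nabla w\in L^2$.
* The fourth does so too, by the measure bound in (5.9).

At times outside $G_\varepsilon$, use (5.1), the energy bound and $|\psi_\varepsilon|\le2$. We conclude that
$$\limsup_{\ell\to0}\,\limsup_{\varepsilon\to0}\|\psi_\varepsilon\cdot\nabla w_\varepsilon-\varphi\cdot\nabla w\|_{L^2(U\times(0,T))}\le CA^{-1/2}.\tag{5.12}$$

### Step 6. The momentum equation

Test the momentum equation with $z=\varphi-\psi_\varepsilon$. By (5.7) and (5.9), $\|z(t)\|_3\le C\ell^{2/3}$, and
$$
\begin{aligned}
\Big|\iint h_\varepsilon\cdot(z\cdot\nabla w_\varepsilon)\Big|
&\le\int_0^T\Big(\|u_\varepsilon\|_{L^6(U)}\big(\|\partial_tz\|_{6/5}+\|\nabla u_\varepsilon\|_2\|z\|_3\big)+\|\sigma_\varepsilon\|_2\|\nabla z\|_2\Big)dt\\
&\le C_A|\log\ell|^{-1/2}.
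\end{aligned}
$$
Combine this with (5.12) and the $L^2$ bound on $h_\varepsilon$, and let $\ell\to0$:
$$\limsup_{\varepsilon\to0}\Big|\iint h_\varepsilon\cdot(\varphi\cdot\nabla w_\varepsilon)-\iint h_\varepsilon\cdot(\varphi\cdot\nabla w)\Big|\le CA^{-1/2}.$$
Let $A\to\infty$ and use $h_\varepsilon\rightharpoonup h$. This proves Theorem C. ∎

## 6. Proof of Theorem 2.1

We first record two consequences of the energy bound, valid for $\varepsilon\le1$. Since $\|\nabla u\|_2^2=2\|D\|_2^2$ on $H^1_{0,\sigma}$, (2.2) controls $\nabla u$ in $L^2_{t,x}$. Next, $q=(|w|-R)_+$ is bounded in $H^1_0$ by the energy, and $|S(w)|\le C(1+q^2)$. Hence
$$\|S(w)\nabla u-u\cdot\nabla w+\Gamma h\|_{H^{-1}}\le C(\|u\|_{H^1}+\|h\|_2).\tag{6.1}$$
Testing the first equation with $w-w_0$ now bounds $w-w_0$ in $L^\infty(0,T;H^1_0)$, in terms of $T$ and the data.

### Part 1: existence for fixed $\varepsilon$

This is a standard Galerkin argument. Suppose first that $\Omega$ is bounded or $\mathbb T^3$. Choose increasing finite-dimensional spaces $X_n$ of $\mathbb R^m$-valued test functions and $\mathcal V_n$ of divergence-free test fields, whose unions are $C^1$-dense in the respective test spaces.

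Seek $w_n\in w_0+X_n$ and $u_n\in\mathcal V_n$, with $w_n(0)=w_0$ and with $u_n(0)$ the $L^2$ projection of $u_0$. Define $h_n\in X_n$ by
$$(h_n,\phi)=-(\nabla w_n,\nabla\phi)-\varepsilon^{-2}(W'(w_n),\phi)\qquad(\phi\in X_n).\tag{6.2}$$
Impose the two evolution equations of $(P_\varepsilon)$ against $X_n$ and $\mathcal V_n$. Testing them with $h_n$ and $u_n$ gives (2.2) with equality. So the approximate solutions are global and satisfy the bounds above.

Their pairings with each fixed basis function are equicontinuous in time. By Arzelà–Ascoli and Rellich, along a subsequence,
$$w_n\to w\text{ in }C([0,T];L^2),\qquad u_n\to u\text{ in }L^2_{t,x},\qquad h_n\rightharpoonup h\text{ in }L^2_{t,x}.$$
Let $\Pi_n$ be the $H^1_0$ projection onto $X_n$. Take $\phi=w_n-w_0-\Pi_n(w-w_0)$ in (6.2) and integrate in time. Since $h_n+\varepsilon^{-2}W'(w_n)$ is bounded in $L^2_{t,x}$, we get $\nabla w_n\to\nabla w$ in $L^2_{t,x}$. Also $S(w_n)\to S(w)$ and $V(w_n)\to V(w)$ in $L^2_{t,x}$, by (2.1) and the $L^6$ bound. All terms now pass to the limit, and (2.2) follows by lower semicontinuity.

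For unbounded $\Omega$, solve on an exhaustion by bounded open sets, with compactly supported initial velocities tending to $u_0$. Extend the solutions by $(0,w_0)$. For fixed $\varepsilon$ the order parameters are bounded in $L^2_tH^2_{\rm loc}$, so their gradients converge strongly on compact sets. We pass to the limit as before.

### Part 2: the limit $\varepsilon\to0$

By (2.2) and (6.1), along a subsequence $w_\varepsilon\to w$ in $C([0,T];L^2_{\rm loc})$ and $h_\varepsilon\rightharpoonup h$ in $L^2_{t,x}$. By Fatou's lemma, $w\in N$ a.e.

The momentum equation shows that $(u_\varepsilon(t),\phi)$ is equicontinuous in $t$ for each divergence-free test field $\phi$. So we may also assume that $u_\varepsilon(t)\rightharpoonup u(t)$ in $L^2$ for every $t$, that $u_\varepsilon\to u$ in $L^2(0,T;L^2_{\rm loc})$, and that $\nabla u_\varepsilon\rightharpoonup\nabla u$. As in Part 1, $S(w_\varepsilon)$ and $V(w_\varepsilon)$ converge strongly in $L^2_{\rm loc}$. Every term except the elastic force therefore converges.

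Put $g_\varepsilon=S(w_\varepsilon)\nabla u_\varepsilon+\Gamma h_\varepsilon$ and $\sigma_\varepsilon=V(w_\varepsilon)\nabla u_\varepsilon-S(w_\varepsilon)^*h_\varepsilon$. For $\Omega'\Subset\Omega$, Lemma 3.3 gives
$$\|g_\varepsilon\|_{L^2(\Omega')}+\|\sigma_\varepsilon\|_{L^2(\Omega')}\le C(1+\|h_\varepsilon\|_2)(\|\nabla u_\varepsilon\|_2+\|h_\varepsilon\|_2).$$
The right side is bounded in $L^1(0,T)$. Theorem C applies on $\Omega'$, so the elastic force converges as well. Thus $(u,w,h)$ satisfies the two evolution equations of $(P_\varepsilon)$. The initial data are attained, because the convergence is uniform in time in the weak topology. It remains to identify $h=h_\parallel+h_\perp$.

*The normal part.* The map $w$ is $N$-valued and in $W^{1,1}_{\rm loc}$ in space-time. So $\partial_tw+u\cdot\nabla w$ is tangent to $N$, and
$$\Gamma h_\perp=-S_\perp(w)\nabla u.\tag{6.3}$$

*The tangential part.* We use conservation laws, as in [Ch, Hé]. Let $X_1,\dots,X_l$ be a basis of the Lie algebra of the group in (W3). These matrices are skew, and $X_ay\cdot W'(y)=0$. Hence
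$$\partial_i(X_aw_\varepsilon\cdot\partial_iw_\varepsilon)=X_aw_\varepsilon\cdot h_\varepsilon .$$
This identity passes to the limit.

The vectors $X_ay$ span $T_yN$. So any compactly supported tangent field $\Phi\in H^1\cap L^\infty$ along $w(t)$ can be written as $\sum_a\zeta_aX_aw$, with compactly supported $\zeta_a\in H^1\cap L^\infty$. Since $\partial_iw\cdot X_a\partial_iw=0$, we obtain, for a.e. $t$,
$$\int\nabla w:\nabla\Phi=-\int h\cdot\Phi .$$
Let $\Phi$ be the tangential projection of a test function $\phi$. Then $\nabla w:\nabla\Phi=\nabla w:\nabla\phi+\mathrm{II}_w(\nabla w,\nabla w)\cdot\phi$. This shows that $\tau=h_\parallel\in L^2_{t,x}$.

Together with (6.3), this gives
$$(\nabla w)^Th=(\nabla w)^T\tau,\qquad V\nabla u-S^*h=\tilde V\nabla u-S_\parallel^*\tau,$$
$$V\nabla u:\nabla u+\Gamma|h|^2=\tilde V\nabla u:\nabla u+\Gamma|\tau|^2 .$$
So $(u,w)$ solves $(P_0)$. The energy inequality follows from (2.2) by lower semicontinuity, since the data are well prepared.

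### Part 3: regularity at almost every time

By Fatou's lemma, for a.e. $t$ there are $A<\infty$ and a subsequence along which $\|h_\varepsilon(t)\|_2^2\le A$ and $e_\varepsilon(w_\varepsilon(t))\,dx\rightharpoonup\mu$. Define
$$\Sigma_t=\big\{x\in\Omega:\ \mu(\overline B_r(x))\ge\eta r/2\ \text{ for all }r<\min\{\operatorname{dist}(x,\partial\Omega),\eta/(2A)\}\big\}.$$
This set is relatively closed, and Vitali's covering lemma gives $\mathcal H^1(\Sigma_t)\le C\mu(\Omega)/\eta$. Near any other point, Lemma 3.2 gives a uniform $H^2$ bound for $w_\varepsilon(t)$, which passes to $w(t)$.

### Part 4: weak–strong uniqueness

Let $(\bar u,\bar w)$ be the smooth solution, with tension $\bar\tau$, and let $(u,w)$ be a weak solution. Constants may now depend on $(\bar u,\bar w)$. Put $v=u-\bar u$ and $z=w-\bar w$; note that $z$ is bounded. For a velocity field $f$, set
$$b(w,f)=S_\parallel(w)\nabla f-f\cdot\nabla w,\qquad B(f)=b(w,f)-b(\bar w,f).$$
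Then $|B(f)|\le C|z||\nabla f|+|f||\nabla z|$. Write $K=\mathrm{II}_w(\nabla w,\nabla w)$, and define $\bar K$ in the same way.

Add the energy inequality for $(u,w)$ to the energy identity for $(\bar u,\bar w)$. Subtract the evolution of $\int(u\cdot\bar u+\nabla w:\nabla\bar w)$, which is obtained by using the smooth solution as a test function. For a.e. $t$ the result is
$$
\begin{aligned}
\tfrac12\big(\|v\|_2^2+\|\nabla z\|_2^2\big)(t)&+\int_0^t\!\!\int\Big[\big(\tilde V(w)\nabla u-\tilde V(\bar w)\nabla\bar u\big):\nabla v+\Gamma|\tau-\bar\tau|^2\Big]\\
&\le\int_0^t\!\!\int\Big[-(v\cdot\nabla\bar u)\cdot v-(\tau-\bar\tau)\cdot B(\bar u)+\bar\tau\cdot B(v)+\mathcal R\Big],
\end{aligned}
$$
where $\mathcal R=\partial_tw\cdot\bar K+\partial_t\bar w\cdot K$.

Let $P$ be the projection onto $T_wN$, and $P^\perp=\mathrm{Id}-P$. Since $P\partial_tw=\partial_tw$, $PK=0$ and $\partial_t\bar w\cdot\bar K=0$,
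$$\mathcal R=\partial_tz\cdot P\bar K+P^\perp\partial_t\bar w\cdot(K-\bar K).$$
We have $|P\bar K|+|P^\perp\partial_t\bar w|\le C|z|$ and $|K-\bar K|\le C(|z|+|\nabla z|+|\nabla z|^2)$. Hence
$$|\mathcal R|\le C\big(|z||\partial_tz|+|z|^2+|\nabla z|^2\big).$$
Moreover $\partial_tz=b(w,v)+B(\bar u)+\Gamma(\tau-\bar\tau)$, so
$$|z||\partial_tz|\le C|z|\big(|\nabla v|+|\tau-\bar\tau|\big)+C\big(|v|^2+|z|^2+|\nabla z|^2\big).$$
The last bound also controls $\frac d{dt}\|z\|_2^2$.

The spatial integral of the viscous term is at least $C^{-1}\|\nabla v\|_2^2-C\|z\|_2^2$. After absorbing $\nabla v$ and $\tau-\bar\tau$ by Young's inequality, $y=\|v\|_2^2+\|z\|_{H^1}^2$ satisfies $y(t)\le C\int_0^ty$ for a.e. $t$. Thus $y=0$.

This completes the proof of Theorem 2.1, and hence of Theorems A and B. ∎
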